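\documentclass{amsart}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\ag}{\mathfrak a}
\newcommand{\cg}{\mathfrak c}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kg}{\mathfrak k}
\newcommand{\lgot}{\mathfrak l}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rg}{\mathfrak r}
\newcommand{\sg}{\mathfrak s}
\newcommand{\tg}{\mathfrak t}
\newcommand{\ug}{\mathfrak u}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Xc}{\mathcal X}
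\newcommand{\Zc}{\mathcal Z}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Eul}{Eul}

\begin{document}

\title[Quantization and branching laws]{Spin$^{\rm c}$-quantization and the branching laws of the standard representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a pair of real reductive groups, we show that the branching multiplicity of two standard Harish-Chandra modules is the $\spinc$-index of a symplectic reduction of coadjoint orbits, as soon as this reduction is compact. The moment map need not be proper, and both modules may have continuous parameters.
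\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction and statement of the results}

The orbit method predicts that the restriction of a representation to a subgroup is governed by the projection of its coadjoint orbit. Paradan \cite{P03} proved this for the restriction of a discrete series to a maximal compact subgroup. Here we treat non-compact reductive subgroups, and all the standard modules of both groups.

\subsection{Standard modules and multiplicities}

Let $H\subset G_1$ be the identity components of the groups of real points of two connected reductive algebraic groups, the first being an algebraic subgroup of the second. We assume throughout that {\em $\h$ contains no non-zero ideal of $\g_1$}. Equivalently, $\h$ acts faithfully on $\g_1/\h$. We put $G=G_1\times H$ and embed $H$ diagonally. Let $\theta$ be a Cartan involution of $G$ preserving the two factors and the diagonal. Let $K\subset G$ and $K_H\subset H$ be the corresponding maximal compact subgroups.

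Let $TA$ be a $\theta$-stable Cartan subgroup of $G$, and let $M_PAN$ be an associated cuspidal parabolic subgroup. Let $\delta$ be a discrete series representation of $M_P$, with Harish-Chandra parameter $\lambda\in\tg_0^*$. For $\nu\in\ag^*$ with weakly dominant real part, the {\em standard module} $\Pi(\delta,\nu)$ is the Harish-Chandra module of $\Ind_{M_PAN}^G(\delta\otimes e^\nu)$. It is a product $\Pi_1\boxtimes\Pi_2$ of standard modules of $G_1$ and of $H$.

Every irreducible Harish-Chandra module is a quotient of a standard module. If $\eta\in\ag_0^*$ and $\lambda+\eta$ is regular, then $\Pi(\delta,i\eta)$ is an irreducible tempered representation attached to the coadjoint orbit of $\lambda+\eta$. We study the multiplicities
$$
m(\delta,\nu)=\dim\Hom_{\h,K_H}(\Pi_1,\Pi_2^\vee).
$$

For a regular $\Lambda\in\tg_0^*\oplus\ag_0^*$, write $\Oc_\Lambda=G\cdot\Lambda=\Oc_1\times\Oc_2$. Let $p:\g_1^*\to\h^*$ be the projection. The {\em reduced space} is
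$$
M_\Lambda=(\Oc_\Lambda\cap\h^\perp)/H=\big(\Oc_1\cap p^{-1}(-\Oc_2)\big)/H .
$$

\subsection{Quantization commutes with reduction}

The principle of Guillemin and Sternberg \cite{GS} suggests that $m(\delta,\nu)$ is the quantization of a reduced space. For compact groups this is a theorem \cite{GS,MS}, whose $\spinc$ form is proved in \cite{P03,PV}.

For a maximal compact subgroup of $G_1$, the formula of \cite{P03} was extended to tempered representations with regular parameters by Duflo and Vergne \cite{DV}, and to all standard representations by Hochs, Song and Yu \cite{HSY}. For non-compact $H$, Paradan \cite{P19} proved it for a discrete series whose restriction is admissible, a condition equivalent to the properness of $p$ on $\Oc_1$ (see also \cite{DVa}). All these formulas rest on a proper moment map. In the non-proper case, asymptotic relations between restrictions and orbits were obtained in \cite{HHO,NV}.

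The idea of computing a multiplicity as an Euler characteristic, after showing that higher $\Ext$ groups vanish, was put forward by Prasad \cite{Pr}. See \cite{Li,WZ} for real groups.

\subsection{The results}

We call $\Lambda=\lambda'+\eta$ {\em generic} if it avoids a finite union of proper subspaces, described in Subsection \ref{ss.W}. When $\lambda'$ is rational and close to $\lambda$, we will see that $M_\Lambda$ is then a K\"ahler orbifold, on which $\delta$ defines a $\spinc$ structure. For $\lambda'=\lambda$ this structure is a $\spinc$ prequantization in the sense of \cite{P03}. If $M_\Lambda$ is compact, we denote by $\Qc(M_\Lambda)$ the index of its Dirac operator, with $\Qc(\emptyset)=0$.

\begin{theo}\label{main}
Let $\Pi(\delta,\nu)=\Pi_1\boxtimes\Pi_2$ be any standard module.

(i) $\Ext^i_{\h,K_H}(\Pi_1,\Pi_2^\vee)=0$ for $i>0$.

(ii) Let $\Lambda=\lambda'+\eta$ be generic, where $\lambda'$ is equal to $\lambda$, or is rational and close enough to $\lambda$. If $M_\Lambda$ is compact, then
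$$
m(\delta,\nu)=\Qc(M_\Lambda).
$$
\end{theo}

The formula holds for every $\nu$, including the points of reducibility. The neighbourhood of $\lambda$ depends neither on $\nu$ nor on $\eta$, and no relation between $\nu$ and $\eta$ is required. Taking $\nu=i\eta$ gives the rule predicted by the orbit method.

\begin{coro}\label{cor1}
Let $\pi$ and $\sigma$ be irreducible tempered Harish-Chandra modules of $G_1$ and $H$, attached to regular orbits $\Oc_\pi$ and $\Oc_\sigma$. Suppose that $\Oc_\pi\times(-\Oc_\sigma)$ is generic and that its reduced space is compact. Then
$$
\dim\Hom_{\h,K_H}(\pi,\sigma)=\Qc\Big(\big(\Oc_\pi\cap p^{-1}(\Oc_\sigma)\big)/H\Big).
$$
If the pair of orbits is not generic, the same statement holds after a small shift of the orbits.
\end{coro}

The theorem also constrains the branching of all irreducible representations.

\begin{coro}\label{cor2}
Let $\pi$ and $\sigma$ be irreducible Harish-Chandra modules of $G_1$ and $H$. Write $\pi\boxtimes\sigma^\vee$ as a quotient of $\Pi(\delta,\nu)$, and choose a generic $\Lambda$ as in Theorem \ref{main}.

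(i) If $M_\Lambda$ is compact, then $\dim\Hom_{\h,K_H}(\pi,\sigma)\le\Qc(M_\Lambda)$.

(ii) If $\Hom_{\h,K_H}(\pi,\sigma)\ne0$, then $-\Oc_2\subset p(\Oc_1)$ for every such $\Lambda$.

If $\pi$ is unitary, both assertions hold for the multiplicity of almost every $\sigma$ in the direct integral decomposition of $\pi|_H$.
\end{coro}

\begin{rem}
Theorem \ref{main} concerns Harish-Chandra modules. For direct integrals we prove only the inequality of Corollary \ref{cor2}, and not the equality. We do not compute the multiplicity when the reduced space is non-compact.
\end{rem}

\subsection{Outline of the proof}

There are three obstacles.

$[1]$ The action of $H$ on $\Oc_\Lambda$ and its moment map are in general not proper, so the transversally elliptic symbols of \cite{P03} are not available.

$[2]$ Passing to an associated graded module sends the continuous parameter to $0$. The reduced space there is usually very singular.

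$[3]$ A standard module may be reducible.

\medskip

In Section \ref{s2} we use Nahm's equations to identify $M_\Lambda$ with an algebraic quotient by the complexification of $K_H$. This removes $[1]$. The idea comes from Vergne's proof of the Kostant--Sekiguchi correspondence \cite{Ve}, extended to other orbits in \cite{Bi}.

These quotients form a family over the continuous parameters. In Section \ref{s3} we show that the sheaves which quantize them form a {\em flat} family, even at $0$. One weight inequality allows us to apply both Teleman's quantization theorem and Van den Bergh's theorem on modules of covariants. It is modelled on the inequalities of \cite{P03,PV}, and the room it leaves is filled by Vogan's fine $K$-types. This removes $[2]$.

In Section \ref{s4} we show that this family computes the homology of certain universal modules. We then remove $[3]$ by a projectivity argument.

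\bigskip
\begin{center}{\bf Notation}\end{center}

Gothic letters denote complexified Lie algebras, and a subscript $0$ marks the real form. An invariant form, positive on $\kg_0$ and negative on $\p_0$, identifies $\g$ with $\g^*$. Weights of compact tori are regarded as real.

\begin{itemize}
\item[] $\g=\kg\oplus\p$ and $\h=\rg\oplus\sg$ : Cartan decompositions
\item[] $R$ : complexification of $K_H$, with Lie algebra $\rg$
\item[] $\cg=\tg\oplus\ag$, \quad $r=\dim\ag$
\item[] $d=\frac12(\dim\g-\rk\g)-\dim\h=\frac12(\dim\g_1/\h-\rk\g)$
\item[] $|V|_a$ : sum of the absolute values of the weights of a cocharacter $a$ on $V$
\item[] $|V|^-_a$ : the same sum over the negative weights
\item[] $\Eul$ : Euler characteristic.
\end{itemize}

Let $L$ be the centralizer of $\lambda$ in $G$. It is connected and quasi-split, with maximally split Cartan subgroup $TA$. Let $W$ be its Weyl group on $\ag$. Let $\q=\lgot\oplus\ug$ be the $\theta$-stable parabolic subalgebra defined by $\lambda$, let $\bar\q$ be the opposite one, with group $\bar Q$, and put $S=\dim\ug\cap\kg$. Subscripts $\kg$ and $\p$ denote intersections with $\kg$ and $\p$.

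We use the following parts of Vogan's classification. The representation $\delta$ corresponds to a character $\gamma$ of $T$ with differential $\lambda-\rho(\ug)$. Let $I(\gamma,\nu)$ be the principal series of $L$ induced from a minimal parabolic subgroup for which ${\rm Re}\,\nu$ is weakly dominant. Its lowest $(L\cap K)$-types are called {\em fine}.

\begin{itemize}
\item[(V1)] The cohomological induction functors $\LL_j$ attached to $\q$ satisfy $\LL_S I(\gamma,\nu)\simeq\Pi(\delta,\nu)$, and $\LL_jI(\gamma,\nu)=0$ for $j\neq S$. See \cite[Theorems 6.6.15 and 8.2.4]{Vo}, \cite[Chapter XI]{KV} and \cite[\S9]{ALTV}.
\item[(V2)] Every irreducible quotient of $I(\gamma,\nu)$ contains a fine type. The restriction of a fine type to $T$ is a sum of $W$-conjugates of $\gamma$. See \cite[Chapters 4 and 6]{Vo} and \cite[\S4]{SV}.
\item[(V3)] Write a fine type as $\tau=\C_{\lambda-\rho(\ug)}\otimes\tau_0$ on $\lgot_\kg$. Let $\xi$ be the highest weight of $\tau_0$, let $\rho_c$ be the half sum of the positive roots of $\lgot_\kg$, and let $\rho_L$ be the half sum for a positive system of $\lgot$ making $\xi+2\rho_c$ dominant. Then the projection of $\xi+2\rho_c-\rho_L$ on the dominant chamber is zero \cite[\S\S2, 4]{SV}.
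\end{itemize}

By (V3), $\xi+2\rho_c$ lies in the convex hull of the Weyl conjugates of $\rho_L$. Thus $\langle\xi+2\rho_c,a\rangle\le\frac14|\lgot|_a$ for all $a$. Taking $a$ dominant for $\lgot_\kg$, we see that for any cocharacter $a$ of $(L\cap K)_\C$,
\begin{equation}\label{fine}
\text{the weights of $a$ on $\tau_0$ are at most }\tfrac14\big(|\lgot_\p|_a-|\lgot_\kg|_a\big).
\end{equation}

\section{$\spinc$-quantization of the reduced spaces}\label{s2}

\subsection{An algebraic model}\label{ss.W}

Let $\mathfrak j$ be a Cartan subalgebra of $\h$ or of $\rg$. Consider the non-zero intersections of kernels of weights of $\mathfrak j$ on $\g$, including $\mathfrak j$ itself. A subspace of $\cg$ is {\em special} if it is $G_\C$-conjugate to one of them. There are finitely many special subspaces.

We say that $\Lambda=\lambda'+\eta$ is {\em generic} if $\lambda'$ is orthogonal to no imaginary root, $\eta$ is orthogonal to no other root, and no special subspace is annihilated by both $\lambda'$ and $\eta$. In the rest of this section $\Lambda$ is generic, and $\lambda'$ is rational and close to $\lambda$.

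Consider the smooth variety
$$
\Wc=K_\C\times_{\bar Q\cap K_\C}\bar\q_\p\ \subset\ G_\C/\bar Q\times\g .
$$
The projection $x:\Wc\to\p$ is projective, and $\lambda$ defines an ample rational line bundle $\Lc_\lambda$. Since $L$ is quasi-split, $\dim\Wc-\dim\h=d+r$. Let $\Zc\subset\Wc$ be the subset defined by $x\perp\sg$. Taking the $\lgot$-component of $x$ gives a map
$$
\Wc\longrightarrow\Bc:=\lgot_\p\git(L\cap K)_\C=\ag/W,
$$
with fibres $\Wc_b$. By \cite{KR} the map $\lgot_\p\to\Bc$ is flat, each fibre has finitely many orbits, and the regular fibres are single orbits.

Let $b_0\in\Bc$ be the image of $x_0=-i\eta$, which is regular in $\lgot$. Then
$$
\Wc_{b_0}=K_\C\times_{T_\C\exp\bar\ug_\kg}(x_0+\bar\ug_\p).
$$
On this variety, $\lambda'$ defines a rational line bundle $\Lc_{\lambda'}$, ample relative to $x$. The character $\gamma\otimes\det\ug_\p$ of $T$ defines a line bundle $\tilde\Lc_\gamma$.

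\begin{prop}\label{model}
There is a $K$-equivariant diffeomorphism $\Oc_\Lambda\simeq\Wc_{b_0}$ for which the symplectic form of $\Oc_\Lambda$ is K\"ahler. The group $H$ acts properly and locally freely on $\Oc_\Lambda\cap\h^\perp$. Let $\Zc'$ be the set of points of $\Zc\cap\Wc_{b_0}$ that are semistable for $(R,\Lc_{\lambda'})$. These points are stable, the equations $x\perp\sg$ are transversal along $\Zc'$, and
$$
M_\Lambda\simeq\Zc'/R .
$$
\end{prop}

The canonical bundle $\kappa$ of $\Wc_{b_0}$ has weight $2\rho(\ug_\p)-2\rho(\ug_\kg)$ on $\tg$. Hence $\tilde\Lc_\gamma^2\otimes\kappa^{-1}$ has weight $2\lambda$. As $\Oc_\Lambda$ retracts equivariantly on $K/T$, the bundle $\tilde\Lc_\gamma$ is $\kappa$-prequantum in the sense of \cite{P03} when $\lambda'=\lambda$. Moreover $\kappa$ descends to the canonical bundle of $\Zc'/R$, because $R$ acts trivially on $\det\rg$ and $\det\sg$.

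\begin{defi}
We give $M_\Lambda$ the $\spinc$ structure defined by its complex structure, twisted by the orbifold line bundle $\tilde\Lc_\gamma/R$.
\end{defi}

When $M_\Lambda$ is compact it is projective, and $\Qc(M_\Lambda)=\Eul H^*(\Zc',\tilde\Lc_\gamma)^R$.

\subsection{Nahm's equations}

Let $U$ be the compact form of $G_\C$ with Lie algebra $\kg_0\oplus i\p_0$. Let $\Xc$ be Kronheimer's moduli space of solutions of Nahm's equations on $[0,\infty)$ attached to the regular triple $(\lambda',x_0,0)$. In the gauge $T_0=0$, its points are bounded solutions of $\dot T_1=[T_2,T_3]$ and of the two equations obtained by cyclic permutation.

The quotient $L^2$ metric on $\Xc$ is hyperk\"ahler, with complex structures $I_j$ and K\"ahler forms $\omega_j$. The group $U$ acts with moment maps $\mu_j=T_j(0)$. Let $m_0$ be the constant solution. We use the following facts from \cite{Kr,Biq,Ko}; see also \cite[\S4]{AB}.

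\begin{itemize}
\item For $I_3$, the map $\mu_1+i\mu_2$ is an isomorphism of holomorphic symplectic manifolds from $\Xc$ onto $G_\C\cdot\Lambda$.
\item For $I_1$, the manifold $\Xc$ is the fibre over $x_0$ of the Grothendieck simultaneous resolution, and $\mu_2+i\mu_3$ is its natural map $x$ to $\g$.
\end{itemize}

As $x_0$ is regular in $\lgot$, this fibre is $G_\C\times_{\bar Q}(L_\C\cdot x_0+\bar\ug)$, with $m_0=[1,x_0]$.

Suppose that $Y\in{\rm Lie}\,U$ fixes $m\in\Xc$. Then $\langle\mu_1(m),Y\rangle$ is the weight of $Y$ on the fibre at $m$ of the line bundle defined by $\lambda'$. Indeed both numbers are constant on the components of $\Xc^Y$. Each component contains a point fixed by a maximal torus whose Lie algebra contains $Y$, and such a point is a $U$-translate of $m_0$.

\begin{lem}\label{slope}
Let $j\in\{1,3\}$ and $Y\in{\rm Lie}\,U$. Let $m(t)$ be a gradient trajectory of $\langle\mu_j,Y\rangle$. As $t\to+\infty$, either $m(t)$ converges or $\langle\mu_j(m(t)),Y\rangle\to+\infty$.
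\end{lem}

{\em Proof.} Nahm's equations give $\ddot T_1=-({\rm ad}\,T_2)^2T_1-({\rm ad}\,T_3)^2T_1$. So each $|T_k|^2$ is convex and bounded, hence non-increasing.

The vector field generated by a unit vector $Y'$ is represented by the infinitesimal gauge transformation $\max(0,1-t/\epsilon)Y'$. Its squared norm is therefore at most $C(\epsilon^{-1}+\epsilon|\mu|^2)$, where $\mu=(\mu_1,\mu_2,\mu_3)$. Taking $\epsilon=(1+|\mu|)^{-1}$, we see that $(1+|\mu|)^{1/2}$ is a Lipschitz function on $\Xc$.

If $\langle\mu_j(m(t)),Y\rangle$ is bounded, then $\int|\dot m|^2<\infty$. The trajectory has length $O(\sqrt t)$ at time $t$, so $|\mu(m(t))|=O(t)$. Now $m(t)$ is an orbit of $\exp(\pm itY)$ for the structure $I_j$. The complex moment map along it is a finite sum of real exponentials, so it converges. By the two descriptions of $\Xc$, the point $m(t)$ converges. $\Box$

\subsection{Proof of Proposition \ref{model}}

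The map
$$
\iota(T_1,T_2,T_3)=(\theta T_1,-\theta T_2,-\theta T_3)
$$
is an isometric involution of $\Xc$. It is holomorphic for $I_1$ and antiholomorphic for $I_2$ and $I_3$. Let $F$ be the component of its fixed set containing $m_0$.

For $I_3$, the involution is complex conjugation with respect to $\g_0$. Thus $F=\Oc_\Lambda$, with symplectic form $\omega_1|_F$. For $I_1$, it agrees with $(\q',x)\mapsto(\theta\q',-\theta x)$, since the two maps are holomorphic and $x$ is generically injective. Thus $F=\Wc_{b_0}$. Put
$$
F_0=\{m\in F:\ \mu_j(m)\perp\h\text{ for }j=1,2,3\}.
$$

Take a closed $H_\C$-orbit in $G_\C\cdot\Lambda\cap\h^\perp$. Its stabilizer is reductive. A non-trivial maximal torus of the stabilizer would give a special subspace annihilated by $\Lambda$. This subspace is spanned by cocharacters, so it would be annihilated by both $\lambda'$ and $\eta$. Hence the stabilizer is finite, and it follows that every orbit is closed with finite stabilizer.

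By Lemma \ref{slope}, the Kempf--Ness function on $H/K_H$ of a point of $\Oc_\Lambda\cap\h^\perp$, defined with $\mu_3$, has positive asymptotic slope in every direction. It is strictly convex, so it is proper and has a unique critical point, which is non-degenerate (compare \cite{Mu}). On $F$ we have $\mu_3\in\p$, so the critical point lies in $F_0$. Therefore
$$
\Oc_\Lambda\cap\h^\perp=H\times_{K_H}F_0,\qquad M_\Lambda=F_0/K_H .
$$

Now take a closed $R$-orbit in $\Zc'$, and a maximal torus of its stabilizer. This torus has weight zero on $\Lc_{\lambda'}$, and its Lie algebra is orthogonal to $x$. By genericity it is trivial. So every point of $\Zc'$ is stable.

The Kempf--Ness function of such a point on $R/K_H$, defined with $\mu_1$, also has positive slopes. For a divergent trajectory this is Lemma \ref{slope}. For a convergent trajectory in a rational direction, the slope is a Hilbert--Mumford weight. For an irrational direction $Y$, nearby directions in the torus generated by $Y$ have the same limit. The slope is linear in these directions and positive at the rational ones, so it is positive at $Y$.

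Hence each $R$-orbit in $\Zc'$ meets $F_0$ in one $K_H$-orbit. Conversely, the points of $F_0$ are semistable, since slopes increase along trajectories. This gives $\Zc'/R=F_0/K_H$.

Finally, $U\cap H_\C$ acts locally freely at the points of $F_0$, so its hyperk\"ahler moment map is a submersion there. Taking $\iota$-invariant parts gives the transversality. $\Box$

\section{Quantization commutes with reduction in families}\label{s3}

Fix a fine type $\tau$. Let $\Ec$ be the homogeneous vector bundle on $\Wc$ with fibre $\tau\otimes\det\ug_\p$. Let $\Kc=\Ec\otimes\wedge^\bullet\sg$ be the Koszul complex of the equations $x\perp\sg$, placed in degrees $\le0$. Let
$$
\varpi:\Wc^{ss}\longrightarrow Y=\Wc^{ss}\git R
$$
be the quotient defined by the unshifted bundle $\Lc_\lambda$. We put
$$
\Nc=(\varpi_*\Kc)^R,\qquad \Nc_b=\big(\varpi_*(\Kc|_{\Wc_b})\big)^R .
$$
These are complexes of coherent sheaves on $Y$. As $\Wc$ is flat over $\Bc$, the complex $\Nc_b$ is the derived fibre of $\Nc$ at $b$. This section is devoted to the following result.

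\begin{theo}\label{family}
(i) We have $H^*(\Wc,\Kc)^R=H^*(Y,\Nc)$ and $H^*(\Wc_b,\Kc)^R=H^*(Y,\Nc_b)$.

(ii) The complexes $\Nc$ and $\Nc_b$ have cohomology only in degree $0$, and $\Nc$ is flat over $\Bc$.

(iii) Let $\Lambda$ be as in Theorem \ref{main}, with $M_\Lambda$ compact. Then the support of $\Nc$ is proper over $\Bc$, and for every $b\in\Bc$,
$$
\Eul H^*(Y,\Nc_b)=\dim\tau\cdot\Qc(M_\Lambda).
$$
\end{theo}

\subsection{Localization on the semistable set}

If a cocharacter $a$ of $R$ fixes $w\in\Wc$, we set
$$
c_a(w)=|T_w\Wc|_a^--\tfrac12|\rg|_a .
$$

\begin{lem}\label{weights}
If $a$ is non-trivial, every weight of $a$ on $\Ec_w\otimes\wedge^\bullet\sg$ is strictly smaller than $\wt_a(\Lc_\lambda)_w+c_a(w)$.
\end{lem}

{\em Proof.} To compute the weights on $T_w\Wc$, $\Ec_w$ and $(\Lc_\lambda)_w$, we conjugate by $K_\C$ so that $w$ lies over the base point and $a$ lies in $L_\C$. The tangent space has the weights of $\ug_\kg\oplus\bar\ug_\p\oplus\lgot_\p$. Therefore
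$$
\langle\rho(\ug_\p)-\rho(\ug_\kg),a\rangle=|T_w\Wc|^-_a-\tfrac12|\ug|_a-\tfrac12|\lgot_\p|_a .
$$
The fibre of $\Ec$ is $\C_{\lambda+\rho(\ug_\p)-\rho(\ug_\kg)}\otimes\tau_0$. By (\ref{fine}), its weights are at most
$$
\wt_a(\Lc_\lambda)_w+|T_w\Wc|^-_a-\tfrac14|\g|_a .
$$
The weights on $\wedge^\bullet\sg$ are at most $\frac12|\sg|_a$. To conclude, we use
$$
|\g|_a=|\g_1/\h|_a+2|\rg|_a+2|\sg|_a
$$
and the fact that $|\g_1/\h|_a>0$. $\Box$

\medskip

We use Teleman's theorem \cite{Te} in the form given in \cite{HL}. Let a connected reductive group act on a smooth variety, projective over an affine variety, with an ample linearization. Consider an equivariant vector bundle. Suppose that its weights are $<c_a(w)$ whenever $a$ fixes $w$ and has negative weight on the linearization. Then restriction to the semistable set is an isomorphism on its invariant cohomology.

By Lemma \ref{weights} this applies to each term of $\Kc$. This proves the first equality of Theorem \ref{family} (i). The second follows by taking derived fibres.

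\begin{lem}\label{shift}
For $\lambda'$ close enough to $\lambda$ there is a natural map $f:\Zc'/R\to Y$, and $\Nc_{b_0}$ is the derived direct image under $f$ of the sheaf of invariant sections of $\Ec$.
\end{lem}

{\em Proof.} Fix a maximal torus of $R$. The Hilbert--Mumford functions are linear on the cones of the fan cut out by the weights of $\g$. Their values on the edges of this fan belong to a finite list of linear forms in $\lambda'$, independent of $\eta$. Choose $\lambda'$ so that those forms which are non-zero at $\lambda$ keep their sign.

Then $\Lc_{\lambda'}$-semistable points are $\Lc_\lambda$-semistable. Let $\Omega\subset\Wc_{b_0}$ be the inverse image of an affine open subset of $Y$. A one-parameter limit of a point of $\Omega$ stays in $\Omega$ exactly when its $\Lc_\lambda$-weight is zero. Hence $\Lc_{\lambda'}$-semistability in $\Omega$ agrees with $\Lc_{\lambda'}$-semistability in $\Wc_{b_0}$.

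At a point of $\Omega$ fixed by $a$, the weight of $\Lc_\lambda$ is zero. Also $T\Wc$ and $T\Wc_{b_0}$ differ by a trivial representation. So Lemma \ref{weights} allows us to apply Teleman's theorem to $(\Omega,\Lc_{\lambda'})$. On the semistable set, $\Kc$ resolves $\Ec|_{\Zc'}$ by Proposition \ref{model}. $\Box$

\subsection{A lower bound for the depth}

\begin{lem}\label{depth}
For every closed point $y\in Y$, the local cohomology $H^i_y(\Nc_b)$ vanishes for $i<d$.
\end{lem}

{\em Proof.} Let $V$ and $E$ be representations of a connected reductive group $\Gamma$. Suppose that for each non-trivial cocharacter $a$,
\begin{equation}\label{crit}
\text{the weights of $a$ on $E$ are }<|V|_a^--\tfrac12|{\rm Lie}\,\Gamma|_a .
\end{equation}
The highest weights of $E^*$ are then strongly critical in the sense of \cite{SVdB}. If $V$ has a closed orbit with finite stabilizer, Van den Bergh's theorem (\cite{VdB}, \cite[Theorem 4.4.3]{SVdB}) says that $(\C[V]\otimes E)^\Gamma$ is Cohen--Macaulay. Its depth at the origin is thus at least $\dim V-\dim\Gamma$.

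This bound holds without the hypothesis on orbits. Indeed, choose $V'$ such that $V\oplus V'$ satisfies the hypothesis. Our module has a Koszul resolution of length $\dim V'$ by the modules $(\C[V\oplus V']\otimes E\otimes\wedge^jV'^*)^\Gamma$. Each of them satisfies (\ref{crit}) for $V\oplus V'$, which gives the bound.

Let $w$ be a point of the closed orbit over $y$. Let $\Gamma$ be the identity component of its stabilizer, and $V$ the slice representation. The group $\Gamma$ has weight zero on $(\Lc_\lambda)_w$, and $c_a(w)$ is the right hand side of (\ref{crit}). By Lemma \ref{weights} and Luna's slice theorem \cite{Lu}, each term of $\Nc$ has depth at least $\dim\Wc-\dim\rg$ at $y$. The complex $\Nc$ has length $\dim\sg$, and $\Nc_b$ is obtained from it by a Koszul complex of length $r$. The lemma follows, since $\dim\Wc-\dim\h-r=d$. $\Box$

\subsection{An upper bound for the dimension}

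\begin{lem}\label{dimension}
Let $\Sigma$ be an irreducible closed subvariety of $\varpi(\Zc\cap\Wc_b^{ss})$. Then $\dim\Sigma\le d$. If $\Sigma$ is complete and of dimension $d$, then the Poisson bracket of any two elements of $\C[\g]^H$ vanishes on $\Sigma$.
\end{lem}

{\em Proof.} Let $w$ be a point of $\Wc^{ss}$ with closed $R$-orbit. By the Kempf--Ness theorem, we may move it to a zero of the moment map of $K_H$ on $G_\C/\bar Q\times\g$, where $\g$ has the flat metric. On $\Wc$ the moment map of $U$ takes its values in $\kg$. So the moment map of $U\cap H_\C$ vanishes at $w$ as well. Hence the $H_\C$-orbit of $w$ is closed in the $H_\C$-semistable set, and its stabilizer $\Gamma$ is reductive.

Choose a smooth irreducible $R$-stable locally closed subvariety $D\subset\Zc\cap\Wc_b^{ss}$, made of closed orbits and dominating $\Sigma$. After shrinking $D$, the stabilizers in $H_\C$ of its points are conjugate, and $D$ is contained in
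$$
\Xc_e=G_\C\times_{\bar Q}(L_\C\cdot e+\bar\ug)
$$
for one $e\in\lgot_\p$. The variety $\Xc_e$ is symplectic, with moment map $x$. The involution $(\q',x)\mapsto(\theta\q',-\theta x)$ is antisymplectic and fixes $D$ pointwise.

It follows that for $w\in D$ the space $T_wD$ is isotropic, and meets $\h\cdot w$ in $\rg\cdot w$. It is contained in $(\h\cdot w)^\omega$, because $x\perp\h$ on $D$. By the slice theorem, it is contained in $\h\cdot w+(T_w\Xc_e)^\Gamma$. Therefore $T_wD/\rg\cdot w$ is an isotropic subspace of the symplectic space $V^\Gamma$, where $V=(\h\cdot w)^\omega/\h\cdot w$. In particular $2\dim\Sigma\le\dim V^\Gamma$.

Let $\Gamma_1$ be a maximal torus of $\Gamma$, of dimension $k$. After a conjugation in $G_\C$, it lies in $L_\C$ and fixes $e$. As a virtual representation of $\Gamma_1$,
$$
V=\g-\lgot_e-2(\h-{\rm Lie}\,\Gamma)=\g_1/\h+2\,{\rm Lie}\,\Gamma-\lgot_e .
$$
The representation $\g_1/\h$ is self-dual and infinitesimally faithful, so it has at least $2k$ non-zero weights. The zero weight space of $\lgot_e$ is a centralizer in the reductive algebra $\lgot^{\Gamma_1}$, so it has dimension at least $\rk\g$. Hence
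$$
\dim V^\Gamma\le\dim V^{\Gamma_1}\le(\dim\g_1/\h-2k)+2k-\rk\g=2d .
$$

If $\dim\Sigma=d$, then $T_wD/\rg\cdot w$ is Lagrangian in $V^\Gamma$. If $\Sigma$ is also complete, every $\varphi\in\C[\g]^H$ is constant on $D$. Its Hamiltonian vector defines an element of $V^\Gamma$ orthogonal to this Lagrangian subspace, hence contained in it. So the brackets vanish. $\Box$

\begin{lem}\label{nilp}
Let $x\in\p\cap\h^\perp$ be nilpotent, with closed $R$-orbit. If all the brackets of elements of $\C[\g]^H$ vanish at $x$, then $x=0$.
\end{lem}

{\em Proof.} As above, $H_\C\cdot x$ is closed, with reductive stabilizer $\Gamma$. By the slice theorem, the gradients at $x$ of the invariant polynomials fill the space $([\h,x]^\perp)^\Gamma$.

By the Jacobson--Morozov theorem and averaging, there is a $\Gamma$-fixed $y$ with $[y,x]=x$. Since $x\perp\h$, we have $y\perp[\h,x]$. So $y$ is such a gradient. For every invariant $\varphi$ we get
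$$
0=\langle x,[y,\nabla\varphi(x)]\rangle=-\langle x,\nabla\varphi(x)\rangle .
$$
Thus all homogeneous invariants of positive degree vanish at $x$. Its orbit is closed, so $x=0$. $\Box$

\subsection{Proof of Theorem \ref{family}}

Point (i) has been proved. By Lemma \ref{depth} and local duality, the Grothendieck dual of $\Nc_b$ lies in degrees $\le-d$. By Lemma \ref{dimension}, its cohomology sheaves have supports of dimension $\le d$. The dual of such a sheaf lies in degrees $\ge-d$. By biduality, $\Nc_b$ lies in degrees $\ge0$.

It lies in degrees $\le0$ by construction. So $\Nc_b$ is a Cohen--Macaulay sheaf of pure dimension $d$, or is zero. This holds for every $b$, so $\Nc$ is a sheaf, flat over $\Bc$. This proves (ii).

Suppose now that $M_\Lambda$ is compact. By Lemma \ref{shift}, the support of $\Nc_{b_0}$ is complete. The variety $Y$ is projective over $Y_0=(\p\git R)\times\Bc$. The homotheties of $x$ act on $Y$, preserve the support of $\Nc$, and contract $Y_0$ to its origin.

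Let $\Sigma$ be an irreducible component of the support of $\Nc$, and let $\Sigma_0$ be its image in $Y_0$. The map $\Sigma\to\Bc$ is dominant, with fibres of pure dimension $d$, so it is open. Its image contains $0$ and is stable under homotheties, so it is all of $\Bc$. The fibre of $\Sigma_0$ over $b_0$ is therefore finite and non-empty. Hence $\Sigma_0$ is generically finite over $\Bc$, and the general fibres of $\Sigma$ are complete.

By Lemma \ref{dimension}, the brackets of invariants vanish on these fibres, and so on all of $\Sigma_0$. Over $0\in\Bc$ the element $x$ is nilpotent. Lemma \ref{nilp} shows that the fibre of $\Sigma_0$ over $0$ is the origin. Thus the cone $\Sigma_0$ is finite over $\Bc$, and $\Sigma$ is proper over $\Bc$.

The Euler characteristic of $\Nc_b$ is then independent of $b$. To compute it, pull the family back to the connected set $\ag_{reg}$ of elements of $\ag$ that are regular in $\lgot$. There $\Ec$ splits into $\dim\tau$ line bundles $\tilde\Lc_{\gamma'}$, with $\gamma'\in W\gamma$ by (V2). Each gives a flat summand of $\Nc$, whose Euler characteristic is constant on $\ag_{reg}$. The normalizer of $\ag$ in $L\cap K$ permutes these summands, so the constant does not depend on $\gamma'$. For $\gamma'=\gamma$ and at the point $x_0$, it equals $\Qc(M_\Lambda)$ by Lemma \ref{shift}. $\Box$

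\section{Quantization and the standard modules}\label{s4}

\subsection{A filtered complex}

Let $E$ be an $(\lgot,L\cap K)$-module. Apply the Bernstein functor to the standard projective resolution of $U(\g)\otimes_{U(\bar\q)}(E\otimes\det\ug)$, as in \cite{KV}. We obtain a complex with terms
\begin{equation}\label{res}
U(\g)\otimes_{U(\kg)}\Ind_{L\cap K}^K\big(\wedge^j(\bar\q/\lgot_\kg)\otimes E\otimes\det\ug\big),
\end{equation}
whose homology is $\LL_jE$. These terms are projective $(\h,K_H)$-modules.

Let $C(E)$ be the complex of their $(\h,K_H)$-coinvariants, the $j$-th term being placed in cohomological degree $S-j$. The functor $C$ is exact, and (V1) gives
\begin{equation}\label{ext}
H^{-i}C(I(\gamma,\nu))=H_i(\h,K_H;\Pi(\delta,\nu)).
\end{equation}
The dual of this space is $\Ext^i_{\h,K_H}(\Pi_1,\Pi_2^\vee)$.

For a fine type $\tau$, let $P_\tau=U(\lgot)\otimes_{U(\lgot_\kg)}\tau$. We filter enveloping algebras by giving degree $0$ to $\kg$ and degree $1$ to $\p$. Then $\gr P_\tau=\C[\lgot_\p]\otimes\tau$.

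The restriction map $\C[\lgot]^L\to\C[\Bc]$ is onto, since none of the four exceptions in \cite{He} is quasi-split. Choose central elements $z_1,\dots,z_r$ of $U(\lgot)$ whose symbols restrict to homogeneous coordinates on $\Bc$. Put $Z=\C[z_1,\dots,z_r]$. Its action on the principal series identifies $Z$ with $\C[\ag^*]^W$.

By \cite{KR}, $P_\tau$ is free over $Z$. Its fibre $P_{\tau,\chi}$ at a character $\chi$ of $Z$ is isomorphic to $\Ind_T^{L\cap K}(\tau|_T)$ as a representation of $L\cap K$.

\begin{prop}\label{universal}
For every $\chi$, we have $H^iC(P_{\tau,\chi})=0$ for $i<0$. If $M_\Lambda$ is compact, then $H^*C(P_\tau)$ is finitely generated over $Z$, and
$$
\Eul H^*C(P_{\tau,\chi})=\dim\tau\cdot\Qc(M_\Lambda).
$$
\end{prop}

{\em Proof.} Filter (\ref{res}) by the total degree in $\p$. The graded complex is given by the same construction, with $\g$ replaced by $\kg\ltimes\p$. Take $E=P_\tau$. The part of the differential coming from $\bar\q_\p$ is the Koszul resolution of
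$$
S(\p)\otimes_{S(\bar\q_\p)}\gr P_\tau=\C[\bar\q_\p]\otimes\tau .
$$
The remaining $\bar\ug_\kg$-homology in degree $j$ is sheaf cohomology in degree $S-j$ on $K_\C/(\bar Q\cap K_\C)$, with a twist by $\det\bar\ug_\kg$. So the graded complex of (\ref{res}) is a complex of free $S(\p)$-modules which computes the derived sections of $\Ec$ on $\Wc$.

Taking coinvariants amounts to setting $\sg=0$ and taking $R$-invariants. With Theorem \ref{family} (i), we obtain
$$
H^*(\gr C(P_\tau))=H^*(Y,\Nc),\qquad H^*(\gr C(P_{\tau,\chi}))=H^*(Y,\Nc_0).
$$
The filtrations are exhaustive and bounded below. The assertions now follow from Theorem \ref{family} (ii) and (iii), by the spectral sequences of these filtered complexes. $\Box$

\subsection{The principal series of $L$}

We call a parameter {\em very general} if it avoids a suitable countable union of proper algebraic subsets.

\begin{lem}\label{general}
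Let $\nu'\in i\ag_0^*$ be very general, and let $\chi'$ be the corresponding character of $Z$. Then $P_{\tau,\chi'}$ is a direct sum of $\dim\tau$ irreducible modules $I(\gamma',\nu')$, with $\gamma'\in W\gamma$. If $M_\Lambda$ is compact, each of them satisfies $\Eul H^*C(I(\gamma',\nu'))=\Qc(M_\Lambda)$.
\end{lem}

{\em Proof.} By Bruhat's theorem, the modules $I(\gamma',\nu')$ are irreducible and pairwise inequivalent. By Frobenius reciprocity, $P_{\tau,\chi'}$ maps onto their sum, taken with the multiplicities of the $\gamma'$ in $\tau|_T$. The two sides have the same $(L\cap K)$-types, so this map is an isomorphism.

As $\nu'$ varies, $C(I(\gamma',\nu'))$ is the fibre of a complex of countably generated free $\C[\ag^*]$-modules. The dimensions of its cohomology spaces therefore take one fixed value at all very general points. Since $I(w\gamma,w\nu')\simeq I(\gamma,\nu')$, these dimensions do not depend on $\gamma'$. We conclude by Proposition \ref{universal}. $\Box$

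\medskip

As $P_\tau$ is free over $Z$, the lemma shows that the whole centre of $U(\lgot)$ acts on $P_\tau$ through $Z$. In particular each $P_{\tau,\chi}$ has an infinitesimal character, and has finite length.

\begin{lem}\label{projective}
Let ${\rm Re}\,\nu$ be weakly dominant, and let $\chi$ be the corresponding character of $Z$. There is a non-zero module $J$, with a finite filtration whose subquotients are all isomorphic to $I(\gamma,\nu)$, which is a direct summand of a finite sum of modules $P_{\tau,\chi}$ with $\tau$ fine.
\end{lem}

{\em Proof.} Let $\mathcal A$ be the local factor at $\nu$ of the finite algebra $\C[\ag^*]\otimes_Z\C_\chi$. Let $J$ be the principal series of $L$ induced from the $TA$-module $\gamma\otimes\mathcal A$. It has the required filtration, of length $\dim\mathcal A$.

We claim that $J$ is projective in the category of modules $E$ of finite length with the infinitesimal character of $I(\gamma,\nu)$. Let $\n$ be the nilradical of the inducing subalgebra. We normalize $\ag$-weights in $\n$-homology by the usual $\rho$-shift. By the Casselman--Osborne lemma, the generalized $(\gamma^{-1},-\nu)$-weight space of $H_0(\n,E^\vee)$ is an $\mathcal A$-module. By Frobenius reciprocity, its dual is $\Hom(E^\vee,J^\vee)=\Hom(J,E)$. So it is enough to show that $-\nu$ is never a weight of $H_1(\n,E^\vee)$.

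Suppose that it is. By \cite[Proposition 2.32]{HS}, the space $H_0(\n,E^\vee)$ then has a weight $-\nu-\beta$, where $\beta$ is a non-zero sum of positive restricted roots. By dominance, $|{\rm Re}\,\nu+\beta|>|{\rm Re}\,\nu|$. On the other hand, this weight is the restriction to $\ag$ of a conjugate of $-(d\gamma+\nu)$ under the complex Weyl group of $\lgot$. As $d\gamma$ is central, its real part has norm at most $|{\rm Re}\,\nu|$. This contradiction proves the claim.

Every irreducible quotient of $J$ is a quotient of $I(\gamma,\nu)$. By (V2), $J$ is generated by fine types. So it is a quotient of a finite sum of modules $P_{\tau,\chi}$, and the quotient map splits. $\Box$

\subsection{Proof of Theorem \ref{main}}

Write $I=I(\gamma,\nu)$, and let $\ell$ be the length of the filtration of $J$. By Proposition \ref{universal} and Lemma \ref{projective}, $C(J)$ has no cohomology in negative degrees. The lowest non-zero cohomology space of $C(I)$ injects into that of $C(J)$, because $I\subset J$ and $J/I$ is filtered by copies of $I$. So $C(I)$ has no cohomology in negative degrees. With (\ref{ext}), this proves (i).

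Suppose that $M_\Lambda$ is compact. The same injection shows that $m(\delta,\nu)$ is finite, and we have
$$
\Eul H^*C(J)=\ell\cdot m(\delta,\nu).
$$

Write $J=eP_\chi$, where $P$ is a finite sum of modules $P_\tau$ and $e$ is an idempotent of $\End(P_\chi)$. The algebra $\End(P)$ is finite over $Z$, and its fibre at $\chi$ is $\End(P_\chi)$. So $e$ lifts to an idempotent over a connected \'etale neighbourhood of $\chi$ in ${\rm Spec}\,Z$.

Over this neighbourhood, $C(eP)$ is a bounded complex of flat modules. Its cohomology is finitely generated, by Proposition \ref{universal}. Hence the Euler characteristic of its fibres is constant. The $(L\cap K)$-multiplicities of the fibres of $eP$ are constant as well.

The neighbourhood contains a point lying over a very general $\nu'\in i\ag_0^*$. By Lemma \ref{general}, the fibre of $eP$ at this point is a direct sum of modules $I(\gamma',\nu')$, each of which contributes $\Qc(M_\Lambda)$. Each has the same $(L\cap K)$-types as $I$, so there are $\ell$ of them. Therefore
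$$
\ell\cdot m(\delta,\nu)=\ell\cdot\Qc(M_\Lambda),
$$
which proves (ii). $\Box$

\subsection{Proof of the corollaries}

Corollary \ref{cor1} is the case $\pi\boxtimes\sigma^\vee=\Pi(\delta,i\eta)$ of the theorem.

In Corollary \ref{cor2}, the space $\Hom_{\h,K_H}(\pi,\sigma)$ injects into $\Hom_{\h,K_H}(\Pi_1,\Pi_2^\vee)$. This gives (i). Point (ii) is the case $M_\Lambda=\emptyset$ of (i).

Suppose finally that $\pi$ is unitary, and write its completion as $\int^\oplus\sigma\,\widehat\otimes\,\mathcal H_\sigma\,d\sigma$. The Harish-Chandra module $\pi$ is dense, has countable dimension, and consists of $K_H$-finite $H$-smooth vectors. For almost every $\sigma$, evaluation is therefore an $(\h,K_H)$-map from $\pi$ to $\sigma\otimes\mathcal H_\sigma$ with dense image. So the dual of $\mathcal H_\sigma$ injects into $\Hom_{\h,K_H}(\pi,\sigma)$, and the last assertion follows. $\Box$

\end{document}
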